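# The size of the spherical summands of a 3-manifold of positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bessières, Besson and Maillot proved that a complete orientable 3-manifold of bounded geometry and scalar curvature at least $R_0>0$ is a connected sum of copies of $S^2\times S^1$ and of members of a finite collection of spherical manifolds. We show that the fundamental groups of the spherical summands have order $O(R_0^{-1/\sqrt3})$, and that this exponent is optimal. Bounded geometry may be weakened to lower bounds for the Ricci curvature and for the volume of unit balls. The main tool is a boundary value problem for harmonic spinors on a solid torus.

## 1. Introduction

By Perelman's work, a closed orientable 3-manifold of positive scalar curvature is a connected sum of copies of $S^2\times S^1$ and of *spherical* manifolds $S^3/\Gamma$. For open manifolds one has to allow infinite connected sums, performed along a locally finite graph.

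A metric has *bounded geometry* if its sectional curvature is bounded and its injectivity radius is bounded away from zero. L. Bessières, G. Besson and S. Maillot [BBM] extended Perelman's theorem to complete manifolds of bounded geometry with scalar curvature $R\ge R_0>0$. They showed moreover that the spherical summands belong to a finite collection $\mathcal F$, which depends only on $R_0$ and the bounds on the geometry. Their argument gives no estimate for $\mathcal F$.

M. Gromov [G] and J. Wang [Wa] later obtained the decomposition without bounded geometry. Uniform positivity was then relaxed in [BGS, Ch], and J. You and H. Zhang [YZ] have classified the 3-manifolds carrying complete metrics of positive scalar curvature. In that generality $\mathcal F$ need not be finite. Closer to our subject, C. Dong [D] bounded from below the injectivity radius of open 3-manifolds with bounded curvature and $R\ge R_0$. Upper bounds for the systole or the injectivity radius under topological assumptions are found in [BBEN, Ri].

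Here we determine how large the members of $\mathcal F$ can be.

**Theorem 1.1.** *For every $v>0$ there is $C>0$ with the following property. Let $M$ be a connected, orientable, complete riemannian 3-manifold with $\mathrm{Ric}\ge-2$, whose unit balls have volume at least $v$. Suppose that $R\ge R_0$, where $0<R_0\le1$. Then $M$ is a connected sum of copies of $S^2\times S^1$ and of spherical manifolds $S^3/\Gamma$ with*
$$|\Gamma|\le C\,R_0^{-1/\sqrt3}.$$

Round space forms of injectivity radius at least $1$ satisfy $|\Gamma|=O(R_0^{-1/2})$. This smaller bound is false in general:

**Theorem 1.2.** *There is $c>0$ such that for every $R_0\in(0,c]$, some lens space with fundamental group of order at least $cR_0^{-1/\sqrt3}$ carries a metric with $|\sec|\le1$, $\mathrm{inj}\ge1$ and $R\ge R_0$. Its connected sum with $\mathbf R^3$ carries a complete metric with the same bounds.*

Let us explain informally where the exponent comes from. Set $\alpha=2/\sqrt3$. For a metric $dt^2+f_1^2d\theta_1^2+f_2^2d\theta_2^2$, with $H=(\log f_1f_2)'$ and $X=f_1/f_2$, one has
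$$R/2=-H'-\tfrac34H^2-\tfrac14(\log X)'^2.\tag{1}$$
Hence $|(\log X)'|\le\alpha|H'|/\sqrt{H^2+2R_0/3}$. In a lens space of order $p$, the modulus $X$ has to change by a factor of about $p$ between a minimal torus and one of the cores, while $|H|$ grows from $0$ to about $1$.

Without symmetry, the difficulty is to find the tori. We start from the minimal Heegaard torus of D. Ketover, Y. Liokumovich and A. Song [KLS]. If $p$ is too large, the solid torus on one side carries almost parallel spinors. They define an almost parallel frame, which we integrate to a long, almost flat collar. The construction can be repeated inside the collar, and the level sets of a harmonic function on the resulting tube satisfy a version of (1).

The boundary formula for spinors goes back to E. Witten [Wi]; see also [HMZ]. The level set formula is that of [St, MW]. Boundary Dirac inequalities with flat twists, applied to tori of small Willmore energy, are also used in [YZ].

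*All 3-manifolds are orientable.* We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on the bounds on the geometry.

In Section 2 we reduce to lens spaces and describe the minimal torus. In Section 3 we reduce the theorem to three statements, Propositions A, B and C. Section 4 constructs the spinors, and Sections 5–7 prove the propositions. Section 8 contains the examples and an open question.

## 2. Lens spaces and minimal tori

### 2.1. Reduction to lens spaces

**Theorem 2.1.** *Let $N$ be the connected sum, along a tree, of a lens space of order $p$ and copies of $S^3$. Suppose that $N$ has a complete metric with $\mathrm{inj}\ge10$, $|\nabla^k\mathrm{Rm}|\le C_k$ for all $k$, and $R\ge L^{-2}$, where $L\ge1$. Then $p\lesssim L^\alpha$.*

*Proof of Theorem 1.1 assuming Theorem 2.1.* By [ST], the metric of $M$ starts a complete Ricci flow on a time interval depending only on $v$, with $|\mathrm{Rm}|\le C/t$, $\mathrm{Ric}\ge-C$, and unit balls of volume at least $1/C$. The maximum principle, localised with Perelman's distance cutoff, preserves $R\ge R_0$. By Shi's estimates and [CGT], a fixed rescaling of a fixed time slice has the bounds of Theorem 2.1, with $L\lesssim R_0^{-1/2}$. So $M$ has the decomposition of [BBM]. Cutting each $S^2\times S^1$ along a sphere, we may assume that all pieces are punctured spherical manifolds.

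Let $S^3/\Gamma$ be a summand. By Jordan's theorem $\Gamma$ has an abelian subgroup of bounded index. This subgroup acts freely on $S^3$, so it is cyclic, of order $p$ say. Let $N$ be the corresponding cover of $M$. Its pieces are compact, and one of them carries $\pi_1N$. Hence the others are simply connected and the graph is a tree. Theorem 2.1 gives $|\Gamma|\lesssim p\lesssim L^\alpha$. ∎

From now on $N$ is as in Theorem 2.1, and $K\subset N$ is the punctured lens space. Every noncontractible loop of $N$ meets the compact set $K$.

### 2.2. The minimal torus

We denote the second fundamental form by $\mathrm{II}$ and its trace by $H$.

**Lemma 2.2.** *If $p$ is large, then $N$ contains an embedded minimal torus $\Sigma_0$ with the following properties.*

1. *It separates $N$ into two parts, each with fundamental group $\mathbf Z$ generated by loops of $\Sigma_0$. The two meridians have intersection number $p$.*
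2. *Its intrinsic diameter is at most $40L$.*
3. *There is $y_0\in\Sigma_0$ such that $|\mathrm{II}|\lesssim1/\min(1,d_{\Sigma_0}(\cdot,y_0))$.*
4. *Either $|\mathrm{II}|\lesssim1$, or there is $r_1\le 1$, $r_1\gtrsim1$, such that the component $\mathcal A$ of $\Sigma_0\cap B(y_0,r_1)$ through $y_0$ is an annulus, contractible in $\Sigma_0$, with boundary of length $\lesssim1$.*

*Proof.* Cut $N$ along spheres outside the $100L$-neighbourhood of $K$, and cap off with arbitrary metrics. Every riemannian lens space other than $S^3$ and $RP^3$ contains a minimal Heegaard torus of index at most one [KLS]. Let $\Sigma_0$ be such a torus. It meets $K$.

Where $R\ge L^{-2}$, each point of a stable minimal surface with boundary is at distance less than $6L$ from the boundary [SY]. Of two disjoint domains of $\Sigma_0$, one is stable. Hence $\Sigma_0$ lies within intrinsic distance $20L$ of any point of $\Sigma_0\cap K$. This gives (1) and (2). For (3), take for $y_0$ the centre of a smallest intrinsic ball that is not strictly stable, and apply the curvature estimate for stable surfaces [Sc].

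If $\max|\mathrm{II}|$ is large enough, we use the local description of surfaces of bounded index [CKM, §§2–4]. At the scale $r=1/\max|\mathrm{II}|$ the surface is close to a complete embedded minimal surface of index one, which is a catenoid [LR]. Between this scale and a definite scale $r_1$, the component in question consists of annuli, and its boundary has bounded length. It remains to show that the waist of the catenoid is contractible in $\Sigma_0$.

Suppose it is not. Then it is the meridian of one solid torus. The other solid torus $W$ lies outside the catenoid. Cut $W$ along a strictly mean convex perturbation of the coaxial catenoid of twice the size. After an arbitrarily small conformal change we may round the two convex corners. We obtain a mean convex solid torus whose boundary has $H\gtrsim1/r$ on an annulus of width $\gtrsim r$, parallel to the waist.

Every meridian of this solid torus crosses the annulus at least $p$ times. Take a least area meridian disc with free boundary [MY]. By [SY] it lies where $R>0$, so stability and Gauss–Bonnet give $\int H\,ds\le2\pi$ along its boundary. Hence $p\lesssim1$, a contradiction. ∎

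Fix a small constant $r_0\ll r_1$ and put $B_0=B(y_0,r_0)$. In the first case of (4), take $\mathcal A$ and $B_0$ empty and ignore $y_0$.

## 3. Admissible tori

### 3.1. Definitions

A torus $\Sigma\subset N$ has a unique conformal flat metric $\rho^2g$ of area $1$. We write it as $\mathbf R^2/\mathcal L$, with coordinates $x$, and let $1/D$ be the length of a shortest nonzero vector of $\mathcal L$. Then $D\gtrsim1$, and the flat diameter is comparable to $D$.

Suppose that $\mathrm{II}$ and its derivatives are bounded on an intrinsic disc of definite size. Koebe's theorems, applied to $x$, give at its centre
$$|\nabla^k\log\rho|\lesssim1\quad(k\ge1),\qquad\rho\lesssim1/D.\tag{2}$$

Let $V_0$ be the side of $\Sigma_0$ whose meridian $m$ is the longer in the flat metric. An *inner torus* is either $\Sigma_0$, or a torus $\Sigma\subset V_0$ cobounding with $\Sigma_0$ a region $U(\Sigma)$ such that both inclusions are isomorphisms on $\pi_1$. The closure $V(\Sigma)$ of the rest of $V_0$ has fundamental group $\mathcal L/\mathbf Zm$. We take $H$ positive when $V(\Sigma)$ is mean convex.

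The *modulus* $X=X(\Sigma)$ is the squared flat length of $m$. By Lemma 2.2(1),
$$X(\Sigma_0)\ge p.\tag{3}$$

An inner torus is *regular* if it is $\Sigma_0$, or a level set of a harmonic function whose gradient has norm in $[1/2,2]$ within distance $1$ of it. Fix a constant $\delta\ll r_0$ such that, in every ball of radius $100\delta$ centred outside $B_0$, a regular torus is a union of nearly flat, nearly parallel graphs. We call these graphs *patches*.

Let $X_*$ be a large constant.

**Definition.** A regular torus is *admissible* if $X\ge X_*$ and it has a point $y_*\notin B(y_0,10r_0)$ such that, with $\lambda=\rho(y_*)$ and $A=\lambda^{-2}$,
$$A\le X^{9/10},\qquad A\int_\Sigma H^2\le X^{-1/20}.$$

In that case we set $T=\mathbf R^2/\lambda^{-1}\mathcal L$ and $h=X^{1/30}A$. The flat torus $T$ has area $A$. By (2) its systole is $\gtrsim1$, so $A\gtrsim1$ and $\operatorname{diam}T\lesssim A$.

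**Definition.** A *collar* of an admissible torus $\Sigma$ is an embedding $T\times[1,h]\to V(\Sigma)$ with the following properties.

- The differentials of the coordinates are within $X^{-1/400}$ of an orthonormal coframe $\omega$ with $|\nabla\omega|\le X^{-1/400}$.
- The torus $T\times\{1\}$ is an inner torus, with the same marking as $\Sigma$.
- If $\Sigma\ne\Sigma_0$, the region between these two tori lies within distance $2$ of $\Sigma$.

### 3.2. Reduction to three propositions

**Proposition A.** *If $p/L^\alpha$ is large enough, then $\Sigma_0$ is admissible.*

**Proposition B.** *Every admissible torus has a collar.*

**Proposition C.** *Assume that every admissible torus has a collar. If $\Sigma_0$ is admissible, then $X(\Sigma_0)\lesssim L^\alpha$.*

Together with (3), these propositions prove Theorem 2.1.

## 4. Harmonic spinors

### 4.1. The boundary value problem

For a function $\beta$ of mean zero on $\mathbf R^2/\mathcal L$, put $\|\beta\|^2=\sum_k|k|\,|\hat\beta(k)|^2$. For every patch $P$ we have
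$$\|\beta\|_{L^4(dx)}^2\lesssim D\|\beta\|^2,\qquad\int_P\rho|\beta|^2\lesssim\log(2+D)\,\|\beta\|^2.\tag{4}$$
The first estimate is the Sobolev inequality on a finite cover with both sides comparable to $D$.

For the second, regard $\rho$ as constant on $P$, by (2), and split $\beta$ at frequency $1/\rho$. The high part has squared $L^2(dx)$ norm at most $\rho\|\beta\|^2$. The square of the low part is bounded by
$$\|\beta\|^2\sum_{0<|k|\le1/\rho}|k|^{-1}\lesssim\rho^{-1}\log(2+D)\|\beta\|^2.$$

Let $\Sigma$ be an inner torus and $\nu$ its inward unit normal. We trivialise spinors along the universal cover of $\Sigma$ by the frame $(\rho\partial_1,\rho\partial_2,\nu)$. A spinor bundle twisted by a flat line bundle has *type* $\xi\in\mathbf R^2$ if its sections are $e^{i\xi\cdot x}$ times $\mathcal L$-periodic functions.

On $U(\Sigma)$ every type occurs. On $V(\Sigma)$ the meridian bounds a disc, so spinors are antiperiodic along it. The types that occur there are those with $\xi\cdot m\in\pi+2\pi\mathbf Z$.

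For a unit spinor $\sigma$, let $j(\sigma)$ be the unit vector defined by $\langle j(\sigma),Y\rangle=\langle iY\cdot\sigma,\sigma\rangle$. We write $\xi^\perp$ for the rotation of $\xi$ by a right angle, in the sense dictated by the Clifford conventions.

**Lemma 4.1.** *Let $Y$ be $V(\Sigma)$ or $U(\Sigma)$, and let $H_Y$ be $H$ or $-H$ respectively. Suppose that $D|\xi|$ and $D\|H\|_{L^2}$ are small. Then a bundle of type $\xi$ on $Y$ has a harmonic section $\psi$ whose trace on $\Sigma$ is $\rho^{1/2}e^{i\xi\cdot x}(\sigma+\beta)$, with $\sigma$ a constant unit spinor and $\beta$ of mean zero, such that*
$$\int_Y\Big(|\nabla\psi|^2+\frac R4|\psi|^2\Big)+\frac14\|\beta\|^2\le\langle\xi^\perp,j(\sigma)\rangle-\frac12\int_\Sigma H_Y\rho+CD\int_\Sigma H^2.\tag{5}$$

*Proof.* For harmonic $\psi$, the Lichnerowicz formula identifies the integral on the left with
$$\int_{\partial Y}\langle\mathcal D\psi,\psi\rangle-\tfrac12H_Y|\psi|^2,$$
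where $\mathcal D$ is the Dirac operator of the boundary. If $\psi=\rho^{1/2}\varphi$ on $\Sigma$, conformal covariance gives $\int_\Sigma\langle\mathcal D\psi,\psi\rangle=\int\langle\mathcal D_0\varphi,\varphi\rangle\,dx$, where $\mathcal D_0$ is the flat operator. The eigenvalues of $\mathcal D_0$ are $\pm|\xi+k|$, with $k\in2\pi\mathcal L^*$.

We require the components of $\varphi$ with positive eigenvalue and $k\ne0$ to vanish. If $Y=U(\Sigma)$, we also require the trace on $\Sigma_0$ to lie in the nonpositive spectral subspace. The contribution of $\Sigma_0$ is then nonpositive.

Since $R\ge L^{-2}$, elliptic boundary conditions give Fredholm problems on $Y$ [BB]. Deforming through the metrics $\rho^{2s}g$, whose Dirac kernels have constant dimension, turns our condition into a spectral condition for $\mathcal D$. The latter is a self-adjoint Atiyah–Patodi–Singer condition enlarged by at least one dimension. So the index is positive, and there is a nonzero solution.

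For this solution,
$$\int\langle\mathcal D_0\varphi,\varphi\rangle\,dx\le|\sigma|^2\langle\xi^\perp,j(\sigma/|\sigma|)\rangle-\tfrac12\|\beta\|^2,$$
the first term being zero if $\sigma=0$. By (4) and Young's inequality, $\frac12\int H_Y|\psi|^2$ differs from $\frac12|\sigma|^2\int H_Y\rho$ by at most $\frac14\|\beta\|^2+CD|\sigma|^2\int H^2$. It follows that $\sigma\ne0$, and we normalise it. ∎

Taking $Y=U(\Sigma)$ and $\xi=0$, we obtain:

**Corollary 4.2.** *If $D\|H\|_{L^2}$ is small, then $\int_\Sigma H\rho\ge-CD\int_\Sigma H^2$.*

### 4.2. An almost parallel frame

Set $E=X^{-1/2}+D\int H^2$, and assume that $DE$ is small. Choose orthogonal types $\xi,\xi'$ on $V=V(\Sigma)$, at $45^\circ$ to $m$, whose common length is a large bounded multiple of $E$. Let $\Psi=(\psi_1,\dots,\psi_4)$ be the spinors of Lemma 4.1 of types $\xi,\xi',3\xi,3\xi'$. By (5) and Corollary 4.2,
$$\int_V\big(|\nabla\Psi|^2+L^{-2}|\Psi|^2\big)+\|\beta\|^2\lesssim E,\tag{6}$$
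where $\beta=(\beta_1,\dots,\beta_4)$.

If $S$ is the untwisted spinor bundle, then $\Psi$ is a section of $S\otimes(\ell\oplus\ell'\oplus\ell^3\oplus\ell'^3)$ for two flat line bundles $\ell,\ell'$. The structure group is $G=SU(2)\times U(1)^2$. The orbit of $\sigma=(\sigma_1,\dots,\sigma_4)$ defines a subset $G\sigma$ of each fibre.

**Lemma 4.3.** *On a conical neighbourhood of $G\sigma$ of definite size, there is a scale invariant, equivariant map to oriented orthonormal frames $(e_1,e_2,e_3)$. It has bounded derivatives on the unit sphere and sends $\sigma$ to $(\rho\partial_1,\rho\partial_2,\nu)$. It may be two-valued. In that case the two frames differ by a constant half-turn, and their third vectors make an angle at most $1/10$.*

*Proof.* It suffices to produce two uniformly independent vectors equivariantly. We then apply Gram–Schmidt and a constant rotation. Put $j_i=j(\sigma_i)$, and recall that $\psi_1\otimes\psi_1$ is a null complex tangent vector with values in $\ell^2$.

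If $|j_1+j_3|\ge1/100$, then $z=\langle\psi_3,\psi_1\rangle\in\ell^2$ is bounded away from zero. We take the real and imaginary parts of $\bar z\,\psi_1\otimes\psi_1$. The case $|j_2+j_4|\ge1/100$ is the same. If $|j_1\times j_2|\ge1/100$, we take the vectors associated with $\psi_1$ and $\psi_2$ by $j$.

Suppose that none of these cases occurs. The right-hand side of (5) is nonnegative, so $\langle\xi^\perp,j_i\rangle\ge-|\xi|/100$ for $i=1,3$. Hence $|\langle\xi^\perp,j_1\rangle|\le|\xi|/50$, and likewise for $\xi'$ and $j_2$. As $j_1$ and $j_2$ are nearly collinear, $j_1$ is within $1/20$ of $\pm\nu$. Now $z=\psi_1\wedge\psi_3\in\ell^4$ is bounded away from zero, and we use $\bar z^{1/2}\psi_1\otimes\psi_1$. Its two values differ by the half-turn about $j_1$. ∎

## 5. Proof of Proposition A

By (3), $X/L^\alpha$ is large.

**Step 1.** *We have $D^2\lesssim L$.*

The annulus $\mathcal A$ lifts to the plane. By (2), the flat diameter of a lift is $\lesssim\max_{\partial\mathcal A}\rho\lesssim1/D$. A sufficiently short arc of $\Sigma_0$ either lies in $\mathcal A$, or satisfies $\rho\lesssim1/D$ throughout. So a loop of length $\lesssim L$ represents a vector of $\mathcal L$ of length $\lesssim L/D$.

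By Lemma 2.2(2), such loops generate $\mathcal L$. One of them is not parallel to the shortest vector, and its flat length is at least $D$. This proves Step 1.

Thus $DE\lesssim\sqrt{L/X}$ is small, and Section 4.2 applies. Let $\lambda_0$ be a median of $\rho$ for the measure $dx$.

**Step 2.** *We have $\lambda_0\gtrsim\sqrt X/L$.*

Let $\chi\ge0$ be a scale invariant and $G$-invariant cutoff, supported in the neighbourhood of Lemma 4.3 and equal to $1$ near $G\sigma$. Consider the vector field
$$Z=\chi(\Psi)\,\frac{|\Psi|^4}{\lambda_0+|\Psi|^2}\,e_3,$$
summed over the two branches if necessary. We have $|\operatorname{div}Z|\lesssim|\Psi||\nabla\Psi|$, so (6) gives $\int_{\Sigma_0}\langle Z,\nu\rangle\lesssim LE=L/\sqrt X$.

Where $|\beta|$ is small, $\langle Z,\nu\rangle$ is nonnegative, and it is $\gtrsim\rho^2/\lambda_0$ if in addition $\rho\le\lambda_0$. Elsewhere $|Z|\lesssim\rho^2|\beta|^4/\lambda_0$. By (4), $\int|\beta|^4dx\lesssim(DE)^2$ is small. Hence the flux is $\gtrsim1/\lambda_0$, which proves Step 2.

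The flat area of $\mathcal A$ is $\lesssim\max_{\partial\mathcal A}\rho^2$. So some point of $\Sigma_0\setminus\mathcal A$ has $\rho\gtrsim\min(1,\lambda_0)$. Near that point $\Sigma_0$ is a graph of definite size. Since $r_0$ is small, (2) allows us to move the point out of $B(y_0,10r_0)$. We get
$$A\lesssim\max(1,L^2/X)\le X^{\sqrt3-1}.$$
As $\sqrt3-1<9/10$ and $H=0$, the torus is admissible. ∎

## 6. Proof of Proposition B

Let $\Sigma$ be admissible, and put $\varepsilon=X^{-1/20}$ and $\eta=X^{-1/300}$. Since $D\lesssim1/\lambda$, we have $E\lesssim\varepsilon\lambda$ and $DE\lesssim\varepsilon$, so Section 4.2 applies. Let $t$ be the distance to $\Sigma$ in $V$, and set
$$f=\operatorname{dist}(\lambda^{-1/2}\Psi,\,G\sigma).$$
By (6), $\int|\nabla f|^2\lesssim\varepsilon$. On the set where $f$ is small, the frame of Lemma 4.3 satisfies $\int|\nabla e_i|^2\lesssim\varepsilon$.

### 6.1. Local structure

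A point $q\in V\setminus B_0$ is *good* if $t(q)\ge\delta$ and $f(q)\le\eta$.

**Lemma 6.1.** *Let $q$ be good. On the set of points joined to $q$ by a path of length at most $10$ in $V\setminus B_0$, the following holds.*

1. *The inward normal segments of length $3\delta$ are disjoint and lie in $V$. They define local coordinates $\Phi_0=(x/\lambda,t)$.*
2. *Where $t\ge\delta$, we have $|f-f(q)|\le\eta^2$ and $|\nabla\Psi|^2\lesssim\varepsilon\lambda$.*
3. *Where $\delta\le t\le3\delta$, one branch of the coframe dual to $(e_i)$ is within $C\eta$ of $d\Phi_0$.*

*Moreover $f\le\eta^2$ at the point $p_0$ at height $2\delta$ above $y_*$.*

*Proof.* By (4) and (6), on every patch $\Psi$ differs from the model $\rho^{1/2}(e^{i\xi_i\cdot x}\sigma_i)_i$, where $\xi_i$ is the type of $\psi_i$, by $O(\varepsilon\lambda\log X)$ in squared $L^2$ norm. At the scale of the patches, a component of $V$ is a ball, the region on one side of a graph, or a slab between two graphs.

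In a slab, integration across the slab shows that the two traces of $\Psi$ differ by $O(\varepsilon\lambda)$ in squared $L^2$ norm. The two inward normals are nearly opposite. By Lemma 4.3, the two models therefore differ by a definite fraction of their size. Hence $\rho\lesssim\varepsilon\lambda\log X$ on both faces, and $|\Psi|^2\ll\lambda$ in the mean on the slab.

In the other two cases the Poincaré and trace inequalities hold with uniform constants. So $\lambda^{-1/2}\Psi$ is parallel along radial segments up to $O(\sqrt\varepsilon)$ in $L^2$, both in the interior and on the boundary. Where $t\ge\delta$, interior estimates for harmonic spinors bound $\lambda^{-1/2}\nabla\Psi$ pointwise by $O(\sqrt\varepsilon)$. Following a bounded chain of overlapping balls from $q$, we keep $|\Psi|^2\asymp\lambda$ and never meet a slab. This gives (1) and (2).

On the patches that we meet, $\rho/\lambda$ is nearly constant and the flat frame is close to $(e_i)$, with $L^2$ errors $O(\sqrt{\varepsilon\log X})$. Integration along normal segments gives the same comparison between $\nabla t$ and $e_3$. Hence $\nabla^2t$ is equally small in $H^{-1}$. All derivatives of $t$, of $\log\rho$ and of the flat frame are bounded, so interpolation turns these errors into pointwise errors at most $\eta^2$. This proves (3).

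The last assertion follows in the same way, starting from $\rho(y_*)=\lambda$. ∎

### 6.2. Attaching a flat end

Glue $\Sigma\times(-\infty,0]$ to $V$, and identify this *flat end* with $T\times(-\infty,0]$ by $\Phi_0$. Let $V'$ be the interior of the union of the flat end, the good points, and the normal segments below the good points of height $\delta$. Define a coframe $\omega$ on $V'$ as $d\Phi_0$ for $t\le\delta$ and as the dual of $(e_i)$ for $t\ge2\delta$. In between we interpolate.

The set $V'$ may have a hole at $B_0$. By Lemma 6.1, such a hole is surrounded by the part of the shell $\{2r_0<d(\cdot,y_0)<3r_0\}$ lying above one nearly flat annulus of $\Sigma$. This part of the shell is simply connected, so $\omega$ has a primitive there up to an error $O(\eta)$.

The period of $x/\lambda$ around the annulus is thus $O(\eta)$. It vanishes, because $T$ has systole $\gtrsim1$. So the annulus bounds a disc of $T$ of radius $O(r_0)$. By Lemma 6.1 this disc is too small to contain any other sheet lying below a good point.

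We replace whatever $V'$ contains above this disc and inside the shell by the corresponding piece of a Euclidean ball, which we call a *plug*. It is glued by the approximate primitive, chosen equal to $\Phi_0$ for $t\le\delta$. The coframe extends over the plug with $|d\omega|\lesssim\eta$.

If the frame is two-valued, we extend its second value over $V'$ by the constant half-turn and pass to the resulting double cover. We call the manifold so obtained $\hat V$, and keep the notation $(e_i)$ for the frame dual to $\omega$.

A curve in $\hat V$ is *descending* if its velocity makes an angle less than $60^\circ$ with $-e_3$. We record two properties.

**(a)** We have $|d\omega|\lesssim\eta$ everywhere. Outside the layer formed by $\{\delta\le t\le2\delta\}$ and the plugs, $\int|d\omega|^2\lesssim\varepsilon$. A descending curve spends a length $\lesssim1$ in this layer.

**(b)** If $q$ is good and $f(q)\le\eta/2$, then the ball of radius $1$ about $q$ is relatively compact in $\hat V$.

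### 6.3. Integrating the frame

Let $I(p)$ be the open set of endpoints of descending curves from $p$. We move $p$ upward along the integral curve of $e_3$ through $p_0$, lifted to the branch of Lemma 6.1(3), for a length at most $5h$.

We say that $p$ is *tame* if the following two conditions hold.

- We have $f\le\eta/2$ at the points of $I(p)$ with $t\ge\delta$ outside the plugs.
- There is a map $\Phi:I(p)\to T\times\mathbf R$ with $|d\Phi-\omega|\le1/100$, which equals $\Phi_0$ on the flat end and has height $\Phi_3\ge0$ elsewhere.

The point $p_0$ is tame, with $\Phi=\Phi_0$.

Let $p$ be tame. By (b), descending curves from $p$ can be continued indefinitely. They enter the flat end after a length $\lesssim h$. Let $\mathcal K\subset\mathbf R^3$ be the cone of half-angle $30^\circ$ about $(0,0,-1)$. For $q\in I(p)$, lifting straight rays defines a map $\exp_q:\mathcal K\to I(p)$ such that
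$$\Phi(\exp_qv)=\Phi(q)+v.$$

Two vectors with the same image differ by a vector of $\lambda^{-1}\mathcal L$. Hence for $r\ge1$ the multiplicity of $\exp_q$ on $\{|v|\le2r\}$ is $\lesssim r+r^2/A$. By Cauchy–Schwarz, every function $F$ with $\int F^2\lesssim\varepsilon$ satisfies
$$\int_{v\in\mathcal K,\ r\le|v|\le2r}\frac{|F|(\exp_qv)}{|v|^2}\,dv\lesssim\sqrt{\varepsilon(1+r/A)}.\tag{7}$$
The sum of these bounds over dyadic $r\lesssim h$ is $\lesssim X^{-1/120}$.

**Step 1.** *If $p$ is tame, then $\Phi$ can be chosen so that $|d\Phi-\omega|\lesssim\eta\log X$.*

Let $v$ range over the unit vectors of $\mathcal K$, with normalised measure $dv$. We view $v$ as a vector field through $\Phi$, and denote its flow by $\phi_r^v$. Set
$$\tilde\Phi(q)=\Phi(q)+\iint_0^\infty(d\Phi-\omega)(v)\big(\phi^v_r(q)\big)\,dr\,dv.$$
The integrand vanishes on the flat end. Cartan's formula gives
$$d\tilde\Phi=\omega+\iint_0^\infty(\phi^v_r)^*(i_vd\omega)\,dr\,dv.$$
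By (a) and (7), the last term is $O(\eta\log X)$. The height $\tilde\Phi_3$ decreases along descending curves and vanishes on $\{t=0\}$, so it is nonnegative off the flat end. We replace $\Phi$ by $\tilde\Phi$.

**Step 2.** *If $p$ is tame, then $f\lesssim\eta^2$ at the points of $I(p)$ with $t\ge\delta$ outside the plugs.*

Let $q\in I(p)$ have height $\tau=\Phi_3(q)\ge2$. Apply (7) to $\nabla f$, using the pointwise bound for $|v|\le1$. We find that the mean of $|f\circ\exp_q-f(q)|$ over $\mathcal K\cap\{|v|\le\tau/2\}$ is $\lesssim X^{-1/120}$.

Let $q'$ be the endpoint of a descending arc from $q$ of length at most $\tau/100$, and let $v_0$ be the integral of $d\Phi$ along it. Translating the arc shows that $\exp_{q'}v=\exp_q(v+v_0)$ for $v$ within $\tau/100$ of $(0,0,-\tau/4)$. Hence $|f(q)-f(q')|\lesssim X^{-1/120}$.

A descending curve reaches height $2$ after $O(\log X)$ such arcs. Below that height Lemma 6.1 applies. So $f$ varies by $O(\eta^2)$ along the relevant part of every descending curve from $p$. One of these curves passes through $p_0$, where $f\le\eta^2$. This proves Step 2.

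**Step 3.** *There is $\tau_0>0$, depending on $h$ but not on $p$, such that if $p$ is tame, then so is the point $p'$ at distance $\tau_0$ above it.*

A descending curve $\gamma$ is determined by its origin and the function $\omega(\gamma')$. Compare a curve from $p'$ with the curve from $p$ having the same function. If $\tau_0$ is small, Gronwall's lemma shows that they stay within $\delta/100$ of each other until both are in the flat end. From then on they are parallel.

Hence $I(p')$ lies in the $\delta/100$-neighbourhood of $I(p)$. The bound on $f$ follows from Step 2 and Lemma 6.1. Moreover, the time-$\delta$ flow $\phi$ of $-e_3$ maps $I(p')$ into $I(p)$. By Step 1 and (a), the map $\Phi\circ\phi+(0,0,\delta)$ has the required properties.

**Step 4.** *Conclusion.*

After finitely many applications of Step 3, we reach a tame point $p$ of height at least $4h$. Since $\operatorname{diam}T\ll h$, the image of $\Phi$ contains $T\times(-\infty,2h]$. The map $\Phi$ is injective, because the vertical rays from two points with the same image coincide in the flat end.

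The projection of $I(p)$ to $V'$ is also injective. Indeed, suppose that $I(p)$ contains both lifts of a point. By Lemma 4.3, the deck transformation takes the vertical ray from one lift to a descending curve from the other. So $I(p)$ meets both copies of the flat end. This is impossible, since $\omega$ is close to $d\Phi_0$ on only one of them.

Thus $\Phi^{-1}$ embeds $T\times[1,h]$ in $V$, with the required estimates. Without plugs, the region below is the image of $T\times[0,1]$. In place of each plug, $V$ contains a part cut off by a disc whose boundary is contractible in $\Sigma$. Such a disc separates $V$, and the part is simply connected because $\pi_1\Sigma\to\pi_1V$ is onto. So $T\times\{1\}$ is an inner torus. ∎

## 7. Proof of Proposition C

### 7.1. Harmonic functions on a collar

By a *potential* we mean a harmonic function $w$ on the compact region between two inner tori, which is constant on each of them and has inward flux $1$.

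The energy of a potential on $\{a<w<a'\}$ is at most $a'-a$. Together with interior estimates, this gives
$$\operatorname{osc}_{B_r}w\lesssim(r'-r)^{-3/2}(\operatorname{osc}_{B_{r'}}w)^{1/2}$$
for concentric balls with $r<r'\le1$. By iteration, $|\nabla w|\lesssim1$ at distance at least $1$ from the boundary.

In this section $t$ is the height coordinate of a collar.

**Lemma 7.1.** *There is a constant $b\in(0,1/60)$ with the following property. Let $w$ be a potential whose domain contains the part $\{t\ge h/20\}$ of a collar. Then the level sets meeting $\{h/10\le t\le9h/10\}$ are regular tori. On each of them*
$$A|\nabla w|=1+O(X^{-b}),\qquad A\rho^2=1+O(X^{-b}),$$
*and the modulus is $X(1+O(X^{-b}))$.*

*Proof.* Put $\eta=X^{-1/400}$. In the flat metric of the collar, $u=w-t/A$ satisfies $\Delta u=\operatorname{div}F$ with $|F|\lesssim\eta|\nabla w|$. The flux condition says that $\partial_tu$ and $F_3$ have the same mean on every cross-section.

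Cut the collar into slabs of height $A\gtrsim\operatorname{diam}T$. Fix a large exponent $s$, and let $n_i$ be the $L^s$ mean of $|\nabla u|$ on the $i$th slab. On $2k+1$ consecutive slabs, $\nabla u$ is a Calderón–Zygmund transform of $F$, plus the gradient of a flat harmonic function with constant cross-sectional mean. The latter decays exponentially away from the ends. For a fixed large $k$ we get
$$n_i\le C\eta/A+\tfrac12\max_{|i'-i|\le k}n_{i'}.$$
There are about $X^{1/30}$ slabs, and $n_i\lesssim1$. Iteration gives $n_i\lesssim\eta/A$ away from the ends.

A slab has volume about $A^2\le X^2$. If $s$ is large, the mean of $|A\,dw-dt|$ on each unit ball is therefore at most $\eta^{1/2}$. Since $dt$ is close to an almost parallel form, interior estimates make this bound pointwise, with a smaller power of $\eta$.

The level sets are thus graphs over $T$, of polynomially small slope, with metrics polynomially close to that of $T$. The same Calderón–Zygmund and interior estimates, applied to their harmonic 1-forms, give the assertions about $\rho$ and the modulus. ∎

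On such a family of level sets $\Sigma_w$, put $B(w)=\int_{\Sigma_w}|\nabla w|^2$. The measure $|\nabla w|\,d\mathrm{area}$ is invariant under the normal flow of speed $1/|\nabla w|$, and has mass $1$. The variation formula for $H$, the Gauss equation and Gauss–Bonnet give
$$B'=\int H|\nabla w|,\qquad B''=\int\Big(\big|\nabla^{\Sigma}\log|\nabla w|\big|^2+\tfrac34H^2+\tfrac12|\mathrm{II}^\circ|^2+\tfrac R2\Big),\tag{8}$$
where $\mathrm{II}^\circ$ is the trace-free part of $\mathrm{II}$.

Hence $B$ is convex, and it is close to $1/A$ on an interval of length $\asymp X^{1/30}$. On the levels meeting $\{h/8\le t\le7h/8\}$ we deduce
$$|B'|\lesssim A^{-1}X^{-1/30}.\tag{9}$$
Furthermore, some level in $\{2h/5\le t\le3h/5\}$ has $B''\lesssim A^{-1}X^{-1/15}$. By (8), this level satisfies
$$A\int H^2\lesssim X^{-1/15},\qquad A\lesssim L.\tag{10}$$

### 7.2. The chain of collars

Starting from $\Sigma_0$, we construct tori $\Sigma_i$ as follows. If $\Sigma_i$ is admissible, we take its collar $\mathcal C_i$, and let $\Sigma_{i+1}$ be a level set of the potential of $\mathcal C_i$ satisfying (10). The tori are nested, lie at distance at least $1$ from one another, and all meet $K$. So the construction stops at a torus $\Sigma_n$, with $n\ge1$, which is not admissible.

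Write $X_i,A_i$ for the parameters of $\Sigma_i$. By (10), either $X_n<X_*$ or $A_n>X_n^{9/10}$. In both cases
$$X_n\lesssim A_n^{10/9},\qquad1\lesssim A_n\lesssim L.\tag{11}$$

Now let $w$ be the potential of the region between the torus $\{t=h_0/20\}$ of $\mathcal C_0$ and the top of $\mathcal C_{n-1}$. Consecutive collars have almost the same length, and each begins near the middle of the previous one. So Lemma 7.1, (8) and (9) apply to all levels from the middle of $\mathcal C_0$ to the middle of $\mathcal C_{n-1}$. On this interval let $X(w)$ be the modulus of $\Sigma_w$, and put $y=\log X$.

### 7.3. The differential inequality

The modulus is the energy of the harmonic 1-form $\zeta$ which is Poincaré dual to $m$, and $|\zeta|^2=X\rho^2$. The first variation of the energy gives
$$|X'|=2\,\Big|\int\frac{\mathrm{II}^\circ(\zeta,\zeta)}{|\nabla w|}\Big|\le\sqrt2\,X\int\frac{|\mathrm{II}^\circ|\rho^2}{|\nabla w|}.$$
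By Lemma 7.1, $By'^2\le2(1+CX^{-b})^2\int|\mathrm{II}^\circ|^2$. Cauchy–Schwarz gives $\int H^2\ge B'^2/B$ and $\operatorname{area}\Sigma_w\ge1/B$. Setting $\kappa^2=2/(3L^2)$, we obtain from (8)
$$B''\ge\frac34\,\frac{B'^2+\kappa^2}{B}+\frac{By'^2}{4(1+CX^{-b})^2}\ge\frac{\sqrt{B'^2+\kappa^2}\;|y'|}{\alpha\,(1+Ce^{-by})}.\tag{12}$$

**Claim.** *On the initial interval where $B'<0$, the modulus stays above $X_0/2$.*

We first show that on every level
$$B'\ge-CX^{-b}\sqrt B\,\|H\|_{L^2}.$$
If $D\|H\|_{L^2}\le X^{-b}$, this follows from Corollary 4.2 and $|\nabla w|=\sqrt B\,\rho\,(1+O(X^{-b}))$. Otherwise $\sqrt B\|H\|_{L^2}\gtrsim X^{-b}/A$, because $D\lesssim\sqrt A$, and the inequality follows from (9).

Hence $B''\gtrsim X^{2b}B'^2/B$ where $B'<0$. Combining this with (12), we get
$$|y'|\lesssim\frac{B''}{\sqrt{X_0^{2b}B'^2+\kappa^2}}$$
as long as $B'<0$ and $X\ge X_0/2$. Since $|B'|\lesssim1$, the integral of the right-hand side is $\lesssim X_0^{-b}\log(X_0L)$. We may assume $X_0\ge L$, for otherwise there is nothing to prove. The integral is then small, and the claim follows.

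Integrate (12) over the remaining interval, where $0\le B'$ and the final value of $B'$ is $\lesssim1/A_n$. Since $e^{-by}$ is integrable on $[0,\infty)$, we obtain
$$\log X_0-\log X_n\le\alpha\operatorname{arsinh}(CL/A_n)+C.$$
This also holds, by the claim, if the remaining interval is empty. By (11) and $10/9<\alpha$,
$$X_0\lesssim A_n^{10/9}(L/A_n)^\alpha\lesssim L^\alpha.$$
This proves Proposition C, and with it Theorem 1.1. ∎

## 8. Examples and open questions

### 8.1. Proof of Theorem 1.2

Let $q<p$ be large consecutive Fibonacci numbers, and set
$$L=p^{1/\alpha},\qquad a_\pm=\frac13\pm\frac1{\sqrt3}.$$
On $[1,\pi L/2-1]$ define
$$f_1=c_L\sin^{a_+}(t/L)\cos^{a_-}(t/L),\qquad f_2=c_L\sin^{a_-}(t/L)\cos^{a_+}(t/L),$$
where $c_L$ is chosen so that $f_1(1)=1/\sqrt2$. In the notation of (1),
$$H=\frac4{3L}\cot\frac{2t}L,\qquad(\log X)'=\frac{2\alpha}{L\sin(2t/L)},\qquad R=\frac8{3L^2}.$$

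On $[1-\pi/4,1]$ put $f_1=\sin(t-1+\pi/4)$ and $f_2=f_2(1)$, and proceed symmetrically at the other end. These two caps have $R=2$, and close up the metric to a continuous metric on $S^3$. At $t=1$ the function $H$ drops from $1$ to about $2/3$, and it also drops at the other junction. So (1) gives $R\ge8/(3L^2)$ in the sense of distributions.

The quadratic part of (1) is concave in the derivatives of $\log f_1$ and $\log f_2$. By Jensen's inequality, convolving these two functions with a fixed narrow bump preserves the lower bound. Inside the caps, where the inequality is uniformly strict, we interpolate back to the original functions.

We obtain a smooth metric with $R\ge8/(3L^2)$ and curvature bounded independently of $p$. At distance at least $1/10$ from the core circles,
$$f_1,f_2\gtrsim1,\qquad f_1f_2\gtrsim L^\alpha=p.\tag{13}$$

Divide by the free isometric action generated by $(\theta_1,\theta_2)\mapsto(\theta_1+2\pi q/p,\ \theta_2+2\pi/p)$. The closed geodesics of the torus $\{t=\mathrm{const}\}$ have squared lengths
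$$(2\pi/p)^2(f_1^2j^2+f_2^2k^2),\qquad j=qk-pl,\quad(k,l)\in\mathbf Z^2\setminus\{0\}.$$
If $j$ or $k$ vanishes, the other is a nonzero multiple of $p$, and the length is $\gtrsim1$. Otherwise we use $p^2-pq-q^2=\pm1$, which gives
$$p^2(k^2-kl-l^2)=\pm k^2+(p+2q)jk-j^2.$$
The left-hand side is a nonzero multiple of $p^2$. Hence $p^2\le j^2+k^2+3p|jk|$, and so $|jk|\ge p/6$. By (13), the squared length is $\gtrsim f_1f_2/p\gtrsim1$.

It follows that unit balls have volume $\gtrsim1$, and the injectivity radius is $\gtrsim1$ by [CGT]. The Gromov–Lawson construction [GL], performed in a ball of fixed size in one cap, attaches a cylindrical end and preserves these bounds. A fixed rescaling now gives $|\sec|\le1$, $\mathrm{inj}\ge1$ and $R\gtrsim p^{-\sqrt3}$. Since consecutive Fibonacci numbers have bounded ratio, the theorem follows. ∎

### 8.2. Open questions

We have determined the order of growth of the largest summand, but not the best constant. The proof also uses control of the geometry at unit scale, which the hypotheses on Ricci curvature and volume provide. We do not know whether the same exponent holds under a lower bound for the systole alone.

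**Question.** Is there a constant $C$ such that every metric with $R\ge1$ on $S^3/\Gamma$, with $\Gamma\ne1$, has a noncontractible loop of length at most $C|\Gamma|^{-\sqrt3/2}$?

By Theorem 1.2, no larger exponent is possible.
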